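\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Lift}{\mathrm{Lift}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newcommand{\hcoker}{/\!\!/}
\newcommand{\FG}{\overline{\mathrm{B}\Gamma}}
\newcommand{\lin}[1]{\mathbb{Q}\langle #1\rangle}

\title{A converse to Bott's vanishing theorem and flat manifold bundles}
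\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the map $\B\Gamma_n\to \B O(n)$ has a section after completing its fiber at any prime, and we use this to construct smooth foliations by rational homotopy theory. In particular, a plane field of codimension three on a manifold of any dimension is homotopic to a foliation if and only if the square of the first rational Pontryagin class of its normal bundle vanishes. Thus Bott's obstruction is the only one. It is also the only one in every odd codimension if the higher Pontryagin classes vanish. For every closed manifold $M$, we prove that $\B\Diff^{\delta}(M)\to\B\Diff(M)$ is split surjective on homology with finite coefficients in all degrees. Finally, we determine which bundles of $3$-manifolds become flat after an acyclic change of base.
\end{abstract}
\maketitle

\section{Introduction}
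An h-principle trades a geometric question for a lifting problem, and it is only as useful as our ability to solve that problem. For smooth foliations, the fiber through which one has to lift has enormous and mostly unknown homotopy groups, so general solutions have been limited to spaces of small dimension. Here we solve such problems over spaces of arbitrary dimension without computing these groups. We resolve $\B O(n)$, one prime at a time, by subgroups whose identity components are tori. What remains is a question in rational homotopy theory.

\subsection{Bott's obstruction to integrability}
Let $\Gamma_n$ be the groupoid of germs of $C^\infty$-diffeomorphisms of $\bR^n$. Taking derivatives gives a map
\[
\nu\colon \B\Gamma_n\to \B GL_n(\bR)\simeq \B O(n),
\]
whose homotopy fiber is denoted by $\FG_n$. We call a real vector bundle of rank $n$ over a CW complex \emph{integrable} if its classifying map lifts through $\nu$, that is, if it is the normal bundle of a smooth Haefliger structure \cite{Hae}. By Thurston's existence theorem \cite{Th2}, a plane field of codimension at least $2$ is homotopic to a foliation if and only if its normal bundle is integrable.

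Unless we say otherwise, characteristic classes are rational. Bott \cite{Bott} proved that for an integrable bundle of rank $n$, every polynomial in the Pontryagin classes of degree larger than $2n$ vanishes. Shulman \cite{Sh} found further obstructions among Massey products, and Bott and Heitsch \cite{BH} showed that the vanishing theorem is false integrally. In the positive direction, Haefliger, Mather and Thurston proved that $\FG_n$ is $(n+1)$-connected \cite{Hae,Ma,Th1}. So every bundle over a complex of dimension at most $n+2$ is integrable. The Haefliger--Thurston conjecture predicts that $\FG_n$ is $2n$-connected (see \cite{N4}), which would raise this bound to $2n+1$.

As far as we know, there was no codimension $n\geq 2$ in which the integrable bundles had been characterized in all dimensions. We do this for $n=3$.

\begin{thm}\label{codim3}
Let $\tau$ be a plane field of codimension $3$ on a manifold $V$ of any dimension. Then $\tau$ is homotopic to the tangent field of a smooth foliation if and only if $p_1(TV/\tau)^2=0$ in $H^8(V;\bQ)$.
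\end{thm}

This is the case $k=1$ of the following.

\begin{thm}\label{sharp}
Let $\xi$ be a vector bundle of rank $2k+1\geq3$ over a CW complex, with $p_i(\xi)=0$ for all $i\geq2$. Then $\xi$ is integrable if and only if $p_1(\xi)^{k+1}=0$.
\end{thm}

Both statements come from an existence theorem in which only the rational homology of the base matters. For a bundle $\xi$ over $X$, we write $\dim_{\bQ}(X,\xi)\leq d$ if the orientation double cover of $\xi$ has no rational homology in degrees larger than $d$.

\begin{thm}\label{general}
Let $\xi$ be a vector bundle of rank $n\geq 2$ over a CW complex $X$ with $\dim_{\bQ}(X,\xi)\leq d$. Then $\xi$ is integrable in each of the following cases.
\begin{enumerate}
\item[(a)] The space $\FG_n$ is $d$-connected. This holds for $d\leq n+1$.
\item[(b)] The rank $n$ is odd, $p_i(\xi)=0$ for all $i>r$ where $1\leq r<n/2$, and $d\leq 2n-4r+3$.
\end{enumerate}
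\end{thm}

We apply Theorem~\ref{general} to universal examples. This is how the assumption on the homology of the base disappears.

\begin{cor}\label{formal}
Let $\xi$ be a bundle of rank $n\geq2$ over $X$ which is oriented or has odd rank.
\begin{enumerate}
\item[(i)] If the Pontryagin and Euler classes of $\xi$ vanish, then $\xi$ is integrable. In particular, every plane field of codimension at least $2$ on a sphere is homotopic to a foliation.
\item[(ii)] Suppose that $X$ is formal and that \textup{(a)} or \textup{(b)} holds for some $d$. If the ring generated by the Pontryagin and Euler classes of $\xi$ vanishes in degrees larger than $d$, then $\xi$ is integrable.
\end{enumerate}
\end{cor}

\subsection{Thurston's theorem and smooth bundles}
For a closed connected manifold $M$, Thurston \cite{Th1} proved that making $\mathrm{Homeo}(M)$ discrete does not change the homology of its classifying space. Nariman \cite{N1} gave a proof without foliations in dimensions at most $3$. For the smooth counterpart
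\[
\eta\colon \B\Diff^{\delta}(M)\to\B\Diff(M),
\]
Bott's theorem obstructs surjectivity on rational homology \cite{Mo}. With finite coefficients, Milnor \cite{Mi} proved split surjectivity for Lie groups, and Nariman \cite{N2,N3} proved it in a stable range for surfaces and for connected sums of copies of $S^k\times S^k$. We prove it for all manifolds and in all degrees.

Recall that a smooth $M$-bundle is \emph{flat} if its classifying map lifts through $\eta$. A space is \emph{$A$-acyclic} if it is nonempty and its reduced homology with coefficients in $A$ vanishes. A map is \emph{acyclic} if its homotopy fibers are $\bZ$-acyclic.

\begin{thm}\label{finite}
Let $M$ be a closed connected smooth manifold. Every smooth $M$-bundle over a CW complex $X$ becomes flat after pulling back along a map $X'\to X$ whose homotopy fibers are $\bF_\ell$-acyclic for all primes $\ell$. In particular, for every local system $A$ of finite abelian groups and every $k$, the map
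\[
\eta_*\colon H_k(\B\Diff^{\delta}(M);A)\to H_k(\B\Diff(M);A)
\]
is split surjective.
\end{thm}

\begin{rem}
Using Bockstein homomorphisms, it follows that every torsion class in $H_*(\B\Diff(M);\bZ)$ comes from a flat bundle. Also, a class in the kernel of $\eta^*$ on $H^k(\B\Diff(M);\bZ)$ is divisible by every positive integer. So $\eta^*$ is injective whenever this group is finitely generated.
\end{rem}

In dimension three we also obtain an integral statement.

\begin{thm}\label{three}
Let $W\to X$ be a smooth bundle of closed connected $3$-manifolds, with vertical tangent bundle $T_vW$. It becomes flat after pulling back along some acyclic map $X'\to X$ if and only if $p_1(T_vW)^2=0$ in $H^8(W;\bQ)$. This is always the case if $T_vW$ is oriented and $\dim X\leq5$.
\end{thm}

Hence, for the orientation preserving diffeomorphisms of a closed oriented $3$-manifold, $\eta$ is onto on integral homology in degrees at most $5$. Surjectivity was known in degrees at most $2$, and rationally in degree $3$ \cite{N4}.

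\subsection{Outline}
In Section~\ref{sec2}, we replace $\FG_n$ by a rational space and prove Theorem~\ref{general}(a). In Section~\ref{sec3}, we construct Haefliger structures out of flat structures on torus bundles, and we prove Theorem~\ref{general}(b) and the results on foliations. Section~\ref{sec4} treats flat bundles, and it ends with what our methods leave open.

\section{Resolving $\B O(n)$ by toral subgroups}\label{sec2}
We begin with the idea. Flat vector bundles are integrable. So if $\B O(n)^\delta\to\B O(n)$ were an isomorphism on homology with finite coefficients, as Milnor conjectured, then $\nu$ would have a section after completing its fiber. We do not need the conjecture for this. It suffices to find \emph{some} space mapping to $\B O(n)^\delta$ that has the mod $\ell$ homology of $\B O(n)$. Milnor's transfer argument \cite{Mi} only provides a stable splitting, which does not produce lifts. We use the homotopy decomposition of Jackowski, McClure and Oliver instead.

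\subsection{Conventions and three lemmas}
We write $B=\B O(n)$, $E=\B\Gamma_n$ and $F=\FG_n$. Fibers and pullbacks are always meant in the homotopy sense, and $X\hcoker G$ denotes the homotopy quotient. For spaces $X$ and $E'$ over $B$, let $\Lift(X,E')$ be the space of maps $X\to E'$ over $B$. Taking germs of linear maps at the origin gives the \emph{flat lift} $\B O(n)^\delta\to E$.

Let $F^\wedge_\ell$ be the Bousfield--Kan completion of $F$ at a prime $\ell$, and put $\widehat F=\prod_\ell F^\wedge_\ell$. Since $F$ is simply connected, the following facts hold without any finiteness assumption.
\begin{itemize}
\item If $Z$ is $\bF_\ell$-acyclic, then the inclusion of the constant maps $F^\wedge_\ell\to\mathrm{Map}(Z,F^\wedge_\ell)$ is a weak equivalence. If $F$ is $c$-connected, so is $F^\wedge_\ell$ \cite[Chapters II and VI]{BK}.
\item The fiber of $F\to\widehat F$ is equivalent to the fiber of the rationalization $F_{\bQ}\to(\widehat F)_{\bQ}$. This is the arithmetic square \cite{DDK}.
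\end{itemize}
Let $E^\wedge_\ell\to B$ and $\widehat E\to B$ be the corresponding fiberwise completions of $E\to B$.

\begin{lem}\label{local}
If $Z\to X$ is a map over $B$ with $\bF_\ell$-acyclic fibers, then $\Lift(X,E^\wedge_\ell)\to\Lift(Z,E^\wedge_\ell)$ is a weak equivalence.
\end{lem}
\begin{proof}
This is the map on spaces of sections induced by a map of fibrations over $X$. Over $x\in X$, that map is the equivalence $F^\wedge_\ell\to\mathrm{Map}(Z_x,F^\wedge_\ell)$.
\end{proof}

\begin{lem}\label{fiber}
Let $A$ be $\bZ$ or $\bF_\ell$. If $Y$ is simply connected and $Z\to Y$ induces an isomorphism on $H_*(-;A)$, then its fiber $\Phi$ is $A$-acyclic.
\end{lem}
\begin{proof}
The spectral sequence $H_p(Y;\widetilde H_q(\Phi;A))\Rightarrow H_{p+q+1}(Y,Z;A)$ converges to zero. The first nonzero group $\widetilde H_q(\Phi;A)$ would survive in it.
\end{proof}

\begin{lem}\label{obstruction}
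Let $E''\to E'$ be a map over $B$ whose fiber is simply connected and $(d-1)$-connected. Suppose that the homotopy groups of this fiber are $\bQ$-vector spaces, on which $\pi_1(E')$ acts through $\pi_1(B)=\bZ/2$. If $\dim_{\bQ}(X,\xi)\leq d$, then every lift of the classifying map of $\xi$ to $E'$ lifts further to $E''$.
\end{lem}
\begin{proof}
We lift through the Moore--Postnikov tower. The obstructions lie in $H^{i+1}(X;\pi_i)$ for $i\geq d$, where $\pi_i$ is the $i$-th homotopy group of the fiber. Let $\widetilde X$ be the orientation double cover. By the transfer, this group embeds in $\mathrm{Hom}(H_{i+1}(\widetilde X;\bQ),\pi_i)=0$.
\end{proof}

\subsection{The resolution}
Let $G=SO(n)$. A closed subgroup $P$ is \emph{$\ell$-stubborn} if its identity component is a torus, $\pi_0(P)$ is an $\ell$-group, and $N_G(P)/P$ is a finite group with no nontrivial normal $\ell$-subgroup. Let $\mathcal R$ be the category whose objects are the orbits $G/P$ for all such $P$, and whose morphisms are the $G$-maps.

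\begin{thm}[{Jackowski--McClure--Oliver \cite[Section 1]{JMO}}]\label{JMO}
The morphism sets of $\mathcal R$ are finite, and the natural map
\[
\hocolim_{G/P\in\mathcal R}\,(G/P)\hcoker G\to \B G
\]
induces an isomorphism on homology with $\bF_\ell$-coefficients.
\end{thm}

The point for us is that the indexing category is discrete. Therefore we can make every term of the diagram discrete without changing the category.

\begin{prop}\label{resolution}
There is a map $Z_\ell\to\B O(n)^\delta$ such that the composite $Z_\ell\to B$ has $\bF_\ell$-acyclic fiber. For every subtorus $T$ of the standard maximal torus, the map $\B T^\delta\to\B O(n)^\delta$ factors through $Z_\ell$.
\end{prop}
\begin{proof}
Let $U=\hocolim_{\mathcal R}\,(G/P)^\delta$, on which $G^\delta$ acts. The natural map
\[
U\hcoker G^\delta=\hocolim_{\mathcal R}\,(G/P)^\delta\hcoker G^\delta\longrightarrow\hocolim_{\mathcal R}\,(G/P)\hcoker G
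\]
is given on each term by $\B P^\delta\to\B P$. The fiber of this last map is the classifying space of the Lie algebra of $P$, regarded as a discrete abelian group. That group is uniquely divisible, so the fiber is $\bF_\ell$-acyclic. By Theorem~\ref{JMO}, the map $U\hcoker G^\delta\to\B G$ is an $\bF_\ell$-homology isomorphism. By Lemma~\ref{fiber}, its fiber is $\bF_\ell$-acyclic.

Write $O(n)=G\rtimes\langle\rho\rangle$ for a reflection $\rho$. Conjugation by $\rho$ permutes the $\ell$-stubborn subgroups. It acts on $\mathcal R$ and on the diagram defining $U$, sending $gP$ to $(\rho g\rho^{-1})(\rho P\rho^{-1})$. This extends the action of $G^\delta$ on $U$ to $O(n)^\delta$. Put $Z_\ell=U\hcoker O(n)^\delta$. The pullback of $Z_\ell\to B$ to the double cover $\B G$ is $U\hcoker G^\delta\to \B G$, so the two maps have the same fiber.

Finally, let $P$ be the preimage, in the normalizer of the maximal torus of $G$, of a Sylow $\ell$-subgroup of the Weyl group. Then $N_G(P)/P$ is finite of order prime to $\ell$, so $P$ is $\ell$-stubborn. The torus $T$ fixes the point $eP\in U$, and this gives the factorization.
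\end{proof}

\subsection{Replacing the fiber by a rational space}
Composing with the flat lift gives a point of $\Lift(Z_\ell,E^\wedge_\ell)$. By Lemma~\ref{local}, it comes from a section
\[
s_\ell\colon B\to E^\wedge_\ell .
\]
By Proposition~\ref{resolution}, the pullback of $s_\ell$ to $\B T^\delta$ is homotopic over $B$ to the flat lift.

\begin{defn}
Let $s=(s_\ell)_\ell\colon B\to\widehat E$. We define $E^\flat$ to be the pullback of $B\xrightarrow{s}\widehat E\leftarrow E$, and $F^\flat$ to be the fiber of $E^\flat\to B$.
\end{defn}

So a lift to $E^\flat$ consists of a lift to $E$ together with, for every $\ell$, a homotopy over $B$ from its image in $E^\wedge_\ell$ to the pullback of $s_\ell$.

\begin{prop}\label{flat}
The homotopy groups of $F^\flat$ are $\bQ$-vector spaces. If $F$ is $c$-connected, then $F^\flat$ is $(c-1)$-connected. In particular, $F^\flat$ is $n$-connected.
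\end{prop}
\begin{proof}
The space $F^\flat$ is the fiber of $F\to\widehat F$. This is a map of $c$-connected spaces, and we may take $c\geq n+1$. The first assertion follows from the arithmetic square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}(a)]
Apply Lemma~\ref{obstruction} to $E^\flat\to B$, and compose the resulting lift with $E^\flat\to E$.
\end{proof}

\section{Interpolating between flat structures}\label{sec3}
To go beyond the known connectivity of $F$, we need to construct Haefliger structures by hand. Suppose that a torus bundle is flat on each of $m+1$ open sets covering the base. A convex combination of these flat structures is flat along the level sets of a partition of unity, and we shall use the values of that partition of unity as $m$ transverse coordinates. A dilation then lets us gain one more open set.

\subsection{A Haefliger structure on a join}
Write $n=m+2r$ with $m,r\geq1$. Let $T=(S^1)^r$ act on $\bR^n=\bR^m\times\bC^r$ through the second factor. Put $\ft=\bR^r$, and let $\exp\colon\bC^r\to(\bC^*)^r$ be given by $w\mapsto e^{2\pi i w}$ in each coordinate, so that $\exp(\ft)=T$.

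The $T$-space $K=T\times_{T^\delta}\mathrm{E}T^\delta$ is a model for the fiber of $\B T^\delta\to\B T$. Thus $K\hcoker T\simeq\B T^\delta$, and $K$ is an Eilenberg--MacLane space $K(\ft^\delta,1)$.

\begin{defn}
Let $J=K*\dots*K$ be the join of $m+1$ copies of $K$, with the diagonal $T$-action, and let $D_0=J\hcoker T$. The first copy of $K$ gives a map $\B T^\delta\to D_0$.
\end{defn}

We use Milnor's topology on joins, and we pull back to CW approximations when we classify Haefliger structures. The join coordinates give a map $u\colon D_0\to\Delta^m$. Let $P\to D_0$ be the canonical principal $T$-bundle. Over $\{u_i>0\}$, the space $P$ maps equivariantly to the $i$-th copy of $K$. The locally defined $T$-coordinate of $K$ then gives local trivializations $P\to T$, any two of which differ by a locally constant function. We call them the \emph{$i$-flat} trivializations.

\begin{lem}\label{join}
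The map $D_0\to\B T\to B$ has a lift to $E$ that restricts to the flat lift on $\B T^\delta$.
\end{lem}
\begin{proof}
Identify $\bR^m$ with the hyperplane $\sum v_i=1$ in $\bR^{m+1}$. Choose a smooth partition of unity $t_0,\dots,t_m$ on it with $\supp t_i\subset\{v_i>0\}$. Cover $D_0$ by open sets $W_\alpha$, with trivializations $\chi_\alpha\colon P|_{W_\alpha}\to T$, so small that for each $i$ one of the following holds:
\begin{itemize}
\item $u(W_\alpha)$ is disjoint from $\supp t_i$, in which case we set $\phi_{i\alpha}=0$;
\item $u_i>0$ on $W_\alpha$, and $\exp(\phi_{i\alpha})\chi_\alpha$ is $i$-flat for a continuous map $\phi_{i\alpha}\colon W_\alpha\to\ft$.
\end{itemize}
Put $\Theta_\alpha=\sum_i t_i(u)\phi_{i\alpha}$.

Near a point $x\in W_\alpha\cap W_\beta$, write $\chi_\alpha=\exp(g)\chi_\beta$ with $g$ continuous. If $u(x)\in\supp t_i$, then $c_i=\phi_{i\alpha}+g-\phi_{i\beta}$ is constant near $x$. Summing over these indices $i$, define $\theta_{\alpha\beta}(v)=\sum t_i(v)c_i$. Their functions $t_i$ add up to $1$ near $u(x)$, so
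\begin{equation}\label{transition}
\exp(\Theta_\alpha)\chi_\alpha=\exp(\theta_{\alpha\beta}(u))\exp(\Theta_\beta)\chi_\beta .
\end{equation}
For the same reason, the germ of $\theta_{\alpha\beta}$ at $u(x)$ is independent of $g$ modulo $\bZ^r$, and these germs satisfy the cocycle identity modulo $\bZ^r$. Hence the maps $f_\alpha=(u,0)\colon W_\alpha\to\bR^m\times\bC^r$, together with the germs of the diffeomorphisms
\[
\gamma_{\alpha\beta}(v,z)=\bigl(v,\exp(\theta_{\alpha\beta}(v))z\bigr),
\]
form a smooth Haefliger cocycle.

Along $z=0$, the derivative of $\gamma_{\alpha\beta}$ is block diagonal. So \eqref{transition} identifies the normal bundle with $\bR^m\oplus(P\times_T\bC^r)$. Near the first vertex of $\Delta^m$ we have $t_0=1$, and there the cocycle is that of the $0$-flat structure.
\end{proof}

\subsection{Extending over a cone}
The bundle $P$ is trivialized over the fiber $J$ of $D_0\to\B T$. So the lift of Lemma~\ref{join} restricts to a map $o\colon J\to F$. We kill it by the familiar device of conjugating by a homothety; see \cite{KMM} for a recent use of this device for foliations.

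\begin{lem}\label{null}
The map $o$ is nullhomotopic.
\end{lem}
\begin{proof}
The squaring homomorphism of $T$ induces a self-map of $K$, and hence a map $\psi\colon J\to J$ with $u\circ\psi=u$. We first show that $o\circ\psi\simeq o$.

Over $J$, we take every $\chi_\alpha$ to be the global trivialization, and we take $g=0$. Then $\phi_{i\alpha}$ is a logarithm of the $T$-coordinate of the $i$-th copy of $K$, and $\Theta_\alpha-\Theta_\beta=\theta_{\alpha\beta}(u)$. Pulling back by $\psi$ doubles the functions $\phi_{i\alpha}$, $\Theta_\alpha$ and $\theta_{\alpha\beta}$.

In each Haefliger structure below, the normal bundle has a subbundle tangent to $\bC^r$ with quotient the trivial bundle $\bR^m$. So a framing of this subbundle determines a framing of the normal bundle, up to homotopy. For $o$, the framing in the chart $\alpha$ is $\exp(\Theta_\alpha)$ times the standard basis.

Keep the diffeomorphisms $\gamma_{\alpha\beta}$ and this framing, and replace $f_\alpha$ by
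\[
f_\alpha^\lambda=(u,\lambda\exp\Theta_\alpha),\qquad 0\leq\lambda\leq1 .
\]
This is a homotopy of framed Haefliger structures. At $\lambda=1$, we change coordinates by $z=\exp(w)$ near $w=\Theta_\alpha$. The cocycle becomes
\begin{equation}\label{translation}
f_\alpha=(u,\Theta_\alpha),\qquad \gamma_{\alpha\beta}(v,w)=(v,w+\theta_{\alpha\beta}(v)),
\end{equation}
and the framing becomes constant. The pullback of \eqref{translation} by $\psi$ is obtained from \eqref{translation} by the coordinate change $w\mapsto 2w$. That coordinate change only multiplies the framing by a positive scalar. Hence $o\circ\psi\simeq o$. Since $F$ is simply connected, we need not distinguish free and based homotopies.

Now $J\simeq\Sigma^m K^{\wedge(m+1)}$ is a simply connected suspension, and $H_q(K;\bZ)=\Lambda^q\ft$. Therefore $\widetilde H_j(J;\bZ)$ is a $\bQ$-vector space which vanishes for $j\leq 2m$, and $\psi$ acts on it as multiplication by $2^{j-m}$. Form the self-map $\psi-\mathrm{id}$ of $J$ using the suspension coordinate. It is a homology isomorphism, hence a weak equivalence. Since $o\circ(\psi-\mathrm{id})\simeq o\circ\psi-o$ is nullhomotopic, so is $o$.
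\end{proof}

\begin{prop}\label{D}
There is a map $D\to\B T$ with $(2m+2)$-connected fiber such that the composite $D\to B$ lifts to $E^\flat$.
\end{prop}
\begin{proof}
Let $D=(J*T)\hcoker T$. Its fiber over $\B T$ is $J*T$, which is $(2m+2)$-connected because $J$ is $2m$-connected. As a space over $\B T$, it is the homotopy pushout of
\[
J\hcoker T\longleftarrow (J\times T)\hcoker T\longrightarrow T\hcoker T,
\]
that is, of $D_0\leftarrow J\to *$. This is Ganea's fiber-cofiber construction. By Lemma~\ref{null}, the lift $D_0\to E$ extends to a lift $\sigma\colon D\to E$.

For every prime $\ell$, the spaces $K$ and $J*T$ are $\bF_\ell$-acyclic. Consider the restriction maps
\[
\Lift(\B T,E^\wedge_\ell)\to\Lift(D,E^\wedge_\ell)\to\Lift(\B T^\delta,E^\wedge_\ell).
\]
By Lemma~\ref{local}, the first map and the composite are weak equivalences, so the second map is one too. On $\B T^\delta$, both $\sigma$ and $s_\ell$ are homotopic to the flat lift. Hence they are homotopic on $D$ as lifts to $E^\wedge_\ell$. Therefore $\sigma$ lifts to $E^\flat$.
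\end{proof}

\subsection{From the torus to the orthogonal group}
Since $F^\flat$ is highly connected, our lifting problem is linear in the range that we need. This will allow us to average over the flag manifold.

For a space $\Phi$, let $\lin{\Phi}$ be the simplicial set of rational linear combinations of singular simplices of $\Phi$ with total weight one \cite[Chapter I]{BK}. Its set of components is the affine subspace of $H_0(\Phi;\bQ)$ of elements of augmentation one. For $i\geq1$, each component has $\pi_i=H_i(\Phi;\bQ)$, and the natural map $\Phi\to\lin{\Phi}$ induces the Hurewicz map. We use the same notation when we apply this functor fiberwise.

\begin{proof}[Proof of Theorem~\ref{general}(b)]
Let $n=2k+1$ and $m=n-2r\geq 1$, so that $d\leq 2m+3$. Since $n$ is odd, we have $B\simeq\B SO(n)\times\B\bZ/2$. Let $B'$ be the fiber of the map
\[
(p_{r+1},\dots,p_k)\colon B\to\prod_{r<i\leq k}K(\bQ,4i).
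\]
Then $B'\simeq B_0'\times\B\bZ/2$, where $B_0'$ is simply connected and $H^*(B_0';\bQ)=\bQ[p_1,\dots,p_r]$. The maps $X\to B$ and $\B T\to B$ both lift to $B'$, and we fix such lifts. Let $E^\flat_{B'}$ be the pullback of $E^\flat$ to $B'$. Proposition~\ref{D} gives a diagram of spaces over $B'$,
\[
\lin{\B T}\longleftarrow\lin{D}\longrightarrow\lin{E^\flat_{B'}}\longleftarrow E^\flat_{B'},
\]
where $\lin{-}$ is applied fiberwise over $B'$. We move a lift of $X$ through this diagram from left to right.

\smallskip
\noindent{\bf Step 1:} \emph{The map $\lin{\B T}\to B'$ has a section.} The fiber $\Phi$ of $\B T\to B'$ consists of two copies of the fiber of $\B T\to B_0'$. The ring $H^*(\B T;\bQ)$ is a free module over $\bQ[p_1,\dots,p_r]$. So by the Eilenberg--Moore spectral sequence, $H_*(\Phi;\bQ)$ is concentrated in even degrees.

The average of the two components of $\Phi$ is a component of $\lin{\Phi}$ which is invariant under $\pi_1(B')=\bZ/2$. It defines a subfibration $L\subset\lin{\B T}$ with simply connected fiber. The obstructions to a section of $L$ lie in the groups $H^{i+1}(B';H_i(\Phi;\bQ))$ with $i$ even. These groups vanish, because the double cover $B_0'$ has no rational homology in odd degrees. Thus we obtain a lift $X\to L$.

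\smallskip
\noindent{\bf Step 2:} \emph{This lift comes from $\lin{D}$.} Let $\Phi_D$ be the fiber of $D\to B'$. The map $\Phi_D\to\Phi$ has $(2m+2)$-connected fiber. So the fiber of $\lin{\Phi_D}\to\lin{\Phi}$, whose homotopy groups are $\pi_i=H_{i+1}(\Phi,\Phi_D;\bQ)$, is also $(2m+2)$-connected. We have $\pi_1(L)=\bZ/2$ and $d\leq2m+3$. Hence Lemma~\ref{obstruction} applies to the part of $\lin{D}$ lying over $L$. Composing with the middle arrow, we obtain a lift $X\to\lin{E^\flat_{B'}}$.

\smallskip
\noindent{\bf Step 3:} \emph{This lift comes from $E^\flat_{B'}$.} The space $F^\flat$ is rational and $n$-connected. By the rational Hurewicz theorem, $\pi_i(F^\flat)\to H_i(F^\flat;\bQ)$ is bijective for $0<i\leq2n$ and surjective for $i=2n+1$. So the fiber of $F^\flat\to\lin{F^\flat}$ is rational and $2n$-connected. Since $d\leq 2n-1$, Lemma~\ref{obstruction} applies again. Thus the classifying map of $\xi$ lifts to $E^\flat$, and hence to $E$.
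\end{proof}

\subsection{The universal examples}
\begin{proof}[Proof of Theorems~\ref{sharp} and~\ref{codim3}]
Let $n=2k+1$. The class $p_1^{k+1}$ has degree $2n+2$, so its vanishing is necessary by Bott's theorem.

For the converse, let $Y$ be the fiber of
\[
(p_1^{k+1},p_2,\dots,p_k)\colon B\to K(\bQ,4k+4)\times\prod_{2\leq i\leq k}K(\bQ,4i).
\]
The hypotheses on $\xi$ say that its classifying map lifts to $Y$. So it is enough to show that the universal bundle $\xi_Y$ over $Y$ is integrable. The classes $p_1^{k+1},p_2,\dots,p_k$ form a regular sequence in $H^*(\B SO(n);\bQ)$. By the Serre spectral sequence, the orientation double cover of $Y$ therefore has rational cohomology $\bQ[p_1]/(p_1^{k+1})$. Hence
\[
\dim_{\bQ}(Y,\xi_Y)\leq4k=2n-2,
\]
and Theorem~\ref{general}(b) applies with $r=1$.

Theorem~\ref{codim3} follows from the case $k=1$ and Thurston's existence theorem \cite{Th2}.
\end{proof}

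\begin{proof}[Proof of Corollary~\ref{formal}]
We treat oriented bundles. In odd rank, one multiplies the universal spaces below by $\B\bZ/2$, which does not change the bound on $\dim_{\bQ}$. The ring $R=H^*(\B SO(n);\bQ)$ is a polynomial algebra on Pontryagin and Euler classes, so $\B SO(n)_{\bQ}$ is a product of Eilenberg--MacLane spaces.

For (i), the classifying map lifts to the fiber of $\B SO(n)\to\B SO(n)_{\bQ}$. This fiber is $\bQ$-acyclic, so Theorem~\ref{general}(a) applies to it. A sphere whose tangent bundle splits nontrivially has odd dimension. It then has no rational cohomology in positive even degrees, and the statement about spheres follows.

For (ii), let $I\subset R$ be the ideal generated by the elements of degree larger than $d$ and, in case (b), by the classes $p_i$ with $i>r$. Let $\mathcal M$ be the minimal model of $R/I$. Lift $R\to R/I$ to a map $R\to\mathcal M$, and let $|\mathcal M|\to\B SO(n)_{\bQ}$ be its realization. The pullback
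\[
Y=|\mathcal M|\times_{\B SO(n)_{\bQ}}\B SO(n)
\]
has rational cohomology $R/I$. So its universal bundle is integrable by Theorem~\ref{general}.

By assumption, $R\to H^*(X;\bQ)$ factors through $R/I$. Since $X$ is formal, the composite $\mathcal M\to R/I\to H^*(X;\bQ)$ is induced by a map from $\mathcal M$ to the rational polynomial forms on $X$. This gives a map $X\to|\mathcal M|$ \cite{BG}. Its composite to $\B SO(n)_{\bQ}$ is given by the characteristic classes of $\xi$. Therefore the classifying map of $\xi$ lifts to $Y$.
\end{proof}

\section{Flat manifold bundles}\label{sec4}
Let $M$ be a closed connected manifold of dimension $n$, regarded as a space over $B$ by means of its tangent bundle. Let $\overline{\B\Diff}(M)$ be the fiber of $\eta$. The total space of a flat $M$-bundle carries a Haefliger structure whose normal bundle is the vertical tangent bundle. This gives the map in the following theorem.

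\begin{thm}[Mather--Thurston \cite{Th1,Ma}; see also \cite{Me}]\label{MT}
The map
\[
\overline{\B\Diff}(M)\to\Lift(M,E)
\]
induces an isomorphism on integral homology.
\end{thm}

Since $F$ is $(n+1)$-connected, the target is simply connected. So by Lemma~\ref{fiber}, this map is acyclic.

Now let $W\to X$ be a smooth $M$-bundle, and regard $W$ as a space over $B$ by means of $T_vW$. Let $\mathcal S\to X$ and $\mathcal S^\flat\to X$ be the fibrations whose fibers over $x$ are $\Lift(W_x,E)$ and $\Lift(W_x,E^\flat)$ respectively. Let $X^\delta\to X$ be the pullback of $\eta$ along the classifying map of $W$. The bundle becomes flat over $X^\delta$, and the resulting Haefliger structure gives a map
\[
\mu\colon X^\delta\to\mathcal S
\]
over $X$. On fibers this is the map of Theorem~\ref{MT}, so $\mu$ is acyclic.

\subsection{Finite coefficients}
\begin{proof}[Proof of Theorem~\ref{finite}]
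We first claim that $\Lift(M,E^\flat)$ is $\bF_\ell$-acyclic for every $\ell$. Build $M$ by attaching finitely many cells, one at a time. When we attach a $j$-cell, with $j\leq n$, restriction of lifts is a fibration with fiber $\Omega^jF^\flat$. By Proposition~\ref{flat}, this is a connected simple space whose homotopy groups are $\bQ$-vector spaces. So it is $\bF_\ell$-acyclic, and the claim follows by induction.

Let $X'$ be the pullback of $\mathcal S^\flat\to\mathcal S\xleftarrow{\mu}X^\delta$. The bundle is flat over $X'$, because $X'\to X$ factors through $X^\delta$. The map $X'\to\mathcal S^\flat$ is acyclic, and the fibers of $\mathcal S^\flat\to X$ are $\bF_\ell$-acyclic by the claim. Hence the fibers of $X'\to X$ are $\bF_\ell$-acyclic for all $\ell$.

It follows that $X'\to X$ is an isomorphism on homology with coefficients in any local system of finite abelian groups. For $X=\B\Diff(M)$, this isomorphism factors through $\eta_*$, which gives the splitting.
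\end{proof}

\subsection{Bundles of $3$-manifolds}
\begin{proof}[Proof of Theorem~\ref{three}]
Suppose that $p_1(T_vW)^2=0$. Then $T_vW$ is integrable by Theorem~\ref{sharp}, and a lift $W\to E$ gives a section of $\mathcal S\to X$. The pullback of $\mu$ along this section is an acyclic map $X'\to X$ which factors through $X^\delta$.

Conversely, suppose that $X'\to X$ is acyclic and that the pulled back bundle $W'\to X'$ is flat. Then $p_1(T_vW')^2=0$ by Bott's theorem. Since $W'\to W$ is a homology isomorphism, $p_1(T_vW)^2=0$.

Finally, suppose that $T_vW$ is oriented and $\dim X\leq5$. By the Serre spectral sequence, integration along the fiber is an isomorphism $H^8(W;\bQ)\to H^5(X;\bQ)$. Ebert \cite{Eb} proved that for an oriented bundle with odd dimensional fibers, the fiber integrals of the Hirzebruch classes $L_i(T_vW)$ vanish. In rank three we have $L_2=-p_1^2/45$. Hence $p_1(T_vW)^2=0$.
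\end{proof}

\begin{rem}
The bound $5$ cannot be improved. Morita \cite{Mo} constructed oriented surface bundles $W_0\to X$ over closed $6$-manifolds whose vertical Euler class satisfies $e^4\neq0$. For the bundle $W_0\times S^1\to X$, we then have $p_1^2=e^4\neq0$.
\end{rem}

\subsection{Further discussion}
Our results leave two gaps. First, we have not proved the converse to Bott's theorem for all bundles of odd rank $n\geq5$. Corollary~\ref{formal}(ii) shows that over formal spaces it would follow from the Haefliger--Thurston conjecture. Over other spaces, Shulman's Massey products must be taken into account. In even rank the Euler class adds a further difficulty. For oriented plane bundles, Theorem~\ref{general}(a), applied to the fiber of $e^2\colon\B SO(2)\to K(\bQ,4)$, shows that $e^2=0$ is sufficient. Bott's necessary condition is $e^4=0$.

Second, Theorem~\ref{finite} is only the surjective half of a smooth analogue of Thurston's theorem with finite coefficients. By its proof, the injective half would follow if $E^\flat\to E$ were an equivalence. This amounts to the following question.

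\begin{quest}
Are all homotopy groups of $\FG_n$ vector spaces over $\bQ$?
\end{quest}

\end{document}
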